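\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref,a4wide}

\newcommand{\der}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\numb}{\mathsf{N}}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[An interacting field on complex metrics]{Complex metrics and the spectrum condition for an interacting quantum field}
\author{Claude}
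\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $P(\phi)_2$ model satisfies the positivity of energy axiom of Kontsevich and Segal. On every compact surface, with or without boundary, its amplitudes extend holomorphically from Riemannian metrics to the whole domain of allowable complex metrics, where they are of trace class and obey the gluing law. The coupling constants are arbitrary. After a scalar normalisation the amplitudes have unitary boundary values at every smooth globally hyperbolic metric on a cylinder. This is a Wick rotation that needs neither a Killing field nor an analytic metric. It yields a covariant scattering matrix for metric perturbations and an analytic version of the dominant spectrum condition proposed by Strohmaier. The main tools are energy bounds for the stress energy tensor and an extension theorem for separately holomorphic functions.
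\end{abstract}

\maketitle

\section{Introduction}

Positivity of the energy is what allows a quantum field theory in Minkowski space to be continued to imaginary time. A general spacetime has no energy operator and no preferred time, and it is a basic problem to say what remains of this principle. Two recent approaches look for the answer in the dependence of the theory on the metric.

Strohmaier \cite{S1} describes the stress energy tensor as a connection on a space of Lorentzian metrics, whose parallel transport is the scattering matrix of a metric perturbation. He suggests that positivity of energy should appear as a one-sided regularity of this matrix as a function of the metric \cite[Definition 7]{S1}. The example constructed there is the Klein--Gordon field. In \cite{S2} he proves the corresponding wavefront set bound for the Cauchy evolution of linear wave equations and points out its consequence for matrix elements between finite particle vectors.

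Kontsevich and Segal \cite{KS} make a stronger proposal. They single out a domain of \emph{allowable} complex metrics, which contains the Riemannian metrics and has the Lorentzian ones on its boundary. Their axiom is that the amplitudes of a quantum field theory are holomorphic on this domain. From it they obtain unitary operators for real analytic globally hyperbolic cobordisms \cite[Theorem 5.2]{KS}. The domain has since been used as a selection criterion for complex spacetimes in gravity \cite{W}.

To our knowledge the axiom has not been verified for any interacting theory that is not conformally invariant. Segal's gluing axioms on Riemannian surfaces were proved for $P(\phi)_2$ by Pickrell \cite{Pi} and Lin \cite{Lin}, and for Liouville theory in \cite{GKRV}. In conformal theories the operators attached to annuli have been related to the stress energy tensor in \cite{BGKR,HT}. Wick rotation in curved space is understood for free fields on analytic spacetimes \cite{GW}, and for $P(\phi)_2$ on de Sitter space \cite{BJM}. The difficulty with a complex metric is that the kinetic term is complex, so that there is no measure to perturb.

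Our method has two steps. On a cylinder the change of the state from one circle to the next is generated by the stress energy tensor, smeared with three complex functions. The metric is allowable exactly when these functions have positive real part, and the generator is then a coercive form. This gives holomorphy on cylinders. A general surface cannot be sliced in this way, but the complement of a suitable graph can. We thus obtain holomorphy for metrics that are real near the graph. We then choose many graphs such that no point lies near more than two of them, and combine the resulting partial continuations by a convexity theorem of several complex variables. The use of such a theorem is borrowed from Osterwalder and Schrader \cite{OS}, who applied it to the time differences in a Schwinger function.

{\bf Summary of main results:} For every mass $m>0$ and every polynomial interaction that is bounded below we show that
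\begin{itemize}
\item[(1)] the amplitudes of all compact surfaces are holomorphic on the full allowable domain and satisfy the gluing and reflection axioms there (Theorem \ref{main});
\item[(2)] they have unitary boundary values at all smooth globally hyperbolic metrics on a cylinder (Theorem \ref{lorentz}), which define a covariant and causal scattering matrix (Corollary \ref{scatt});
\item[(3)] all matrix elements of the Lorentzian evolution satisfy an analytic spectrum condition with respect to the metric (Theorem \ref{spec}).
\end{itemize}
Section \ref{cyl} treats cylinders, Section \ref{surf} general surfaces, and Section \ref{lor} the Lorentzian limit. The Riemannian input is reviewed in the appendix.

\subsection{Conventions}
Complex metrics are written in the Riemannian sign convention. A Lorentzian metric $\sg$ has signature $(+,-)$ and corresponds to the complex metric $-\sg$. Spaces of tensors carry the $C^\infty$ topology. A map from an open subset of a complex Fr\'echet space to a Banach space is holomorphic if it is locally bounded and holomorphic on complex lines. We put $S^1=\R/2\pi\mathbb Z$ and $\calC=[0,1]_t\times S^1_x$. A dot stands for $\partial_t$ and a prime on a function of $x$ for $\partial_x$. Inner products are linear in the second slot. The constants $C$ and $\delta>0$ may change from line to line.

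\section{Mathematical setting and formulation of results}

\subsection{Allowable metrics}
A \emph{surface} is a compact smooth two-manifold $\Sigma$ whose $\ell\geq0$ boundary components are parametrised by $S^1$. In two dimensions the definition of \cite{KS} reads as follows.

\begin{definition}
A smooth non-degenerate complex symmetric two-tensor $g$ on $\Sigma$ is \emph{allowable} if $\det g$ has a square root $\nu$, regarded as a density, such that
$$
\Re\nu>0,\qquad \Re\sigma>0,\qquad\text{where }\sigma=\nu g^{-1}.
$$
The open set of allowable metrics is denoted by $\calG(\Sigma)$.
\end{definition}

Diagonalising $\Re\sigma$ and $\Im\sigma$ simultaneously shows that $g$ is allowable if and only if
\begin{equation}\label{polar}
g=g_0(e^{\rmi B}\,\cdot,\cdot),\qquad |\theta_1|+|\theta_2|<\pi,
\end{equation}
where $g_0$ is Riemannian and $B$ is a real $g_0$-symmetric endomorphism with eigenvalues $\theta_1,\theta_2$ (see \cite[Theorem 2.2]{KS}). The pair $(g_0,B)$ is a smooth function of $g$, since $B$ is the transpose of $\arg\nu-\arctan((\Re\sigma)^{-1}\Im\sigma)$. In particular $\calG(\Sigma)$ is contractible. A holomorphic map on $\calG(\Sigma)$ that vanishes on Riemannian metrics therefore vanishes identically. We call this the \emph{identity principle}.

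On $\calC$ we write
\begin{equation}\label{coords}
g=\rho\,(\der x+\rmi\alpha\,\der t)(\der x-\rmi\beta\,\der t),\qquad
n=\tfrac{\alpha+\beta}{2},\quad s=\tfrac{\alpha-\beta}{2},\quad \nu=\rho n .
\end{equation}
Then $\sigma(\der u,\der u)=n^{-1}(\dot u-\rmi s u')^2+n u'^2$, and for $\xi=\tau\,\der t+\der x$
\begin{equation}\label{roots}
\sigma(\xi,\xi)=\frac{(\alpha+\rmi\tau)(\beta-\rmi\tau)}{n}
=2\left(\frac1{\alpha+\rmi\tau}+\frac1{\beta-\rmi\tau}\right)^{-1}.
\end{equation}
Hence $g$ is allowable if
\begin{equation}\label{three}
\Re\alpha>0,\qquad\Re\beta>0,\qquad\Re\nu>0 .
\end{equation}
Conversely, if $\Re\sigma>0$, the two roots in $\tau$ lie in opposite half planes, as one sees by deforming $\sigma$ linearly to the identity. So \eqref{three} describes $\calG(\calC)$, and $\alpha,\beta,\nu,\log\rho$ are holomorphic functions of $g$. The metric is Riemannian when $\beta=\overline\alpha$ and $\nu>0$.

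\subsection{The Riemannian theory}
Fix $m>0$. Let $P$ be zero, or a real polynomial of degree $2q\geq2$ with positive leading coefficient. Put $\omega=(m^2-\partial_x^2)^{1/2}$ on $S^1$, let $\mu$ be the centred Gaussian measure on $\mathcal D'(S^1)$ with covariance $(2\omega)^{-1}$, and set
$$
\calH=L^2(\mu),\qquad \Omega=1,\qquad H_0=\der\Gamma(\omega).
$$
The same symbols $\omega,\mu,\Omega$ are used for several circles.

Let $g$ be a Riemannian metric on $\Sigma$. We denote by $\mathbb E_\Sigma$ the expectation for the Gaussian field $\phi$ whose covariance is the inverse of the form
$$
\int_\Sigma\left(\sigma(\der\phi,\der\phi)+m^2\nu\phi^2\right)+\langle\varphi,\omega\varphi\rangle,\qquad \varphi=\phi|_{\partial\Sigma}.
$$
The interaction is $V_g=\int_\Sigma\nu\,\wick{P(\phi)}_g$. Here Wick ordering is taken with respect to the kernel $-\frac1{2\pi}\log\operatorname{dist}_g$, so it is local and covariant. The \emph{normalised amplitude} $R_P(\Sigma,g)$ is the function of $\varphi$ defined by
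$$
\int \chi\, R_P(\Sigma,g)\,\der\mu=\mathbb E_\Sigma\left[\chi(\varphi)\,e^{-V_g}\right]
$$
for bounded $\chi$. Note that $\langle\Omega,R_0\rangle=1$. Let $\Lambda$ be the Dirichlet-to-Neumann operator of $\Delta_g+m^2$, normalised so that $\langle\varphi,\Lambda\varphi\rangle_{L^2(\der x)}$ is the energy of the solution with boundary value $\varphi$. The \emph{amplitude} is $Z_P=F R_P$, where
\begin{equation}\label{F}
F(\Sigma,g)={\det}_\zeta(\Delta_g+m^2)^{-\frac12}\,
\det\!\left((2\omega)^{-1}(\Lambda+\omega)\right)^{-\frac12}\,
{\det}_\zeta(2\rho^{-\frac12}\omega)^{-\frac14}.
\end{equation}
The Laplacian has Dirichlet boundary conditions and $\rho=g(\partial_x,\partial_x)$ on $\partial\Sigma$. On a closed surface $Z_P=\det_\zeta(\Delta_g+m^2)^{-1/2}\,\mathbb E_\Sigma[e^{-V_g}]$ is the usual partition function.

If $\Sigma$ is cut along parametrised circles into $\Sigma_1$ and $\Sigma_2$, we write $\circ$ for the product of two amplitudes, integrated with respect to $\mu$ over the field on the cut. Up to conventions at the boundary, the Riemannian statements below are those of \cite{Pi,Lin}. They are derived in our conventions in Appendix \ref{app}.

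\begin{proposition}\label{riem}
Let $g$ be Riemannian.
\begin{enumerate}
\item[(a)] $R_P(\Sigma,g)\in\calH^{\otimes\ell}$, with norm locally bounded in $g$. The vector $R_0$ is continuous in $g$ and is a positive multiple of $\exp(-\frac12\langle\varphi,(\Lambda-\omega)\varphi\rangle)$.
\item[(b)] $R_P(\Sigma_1,g)\circ R_P(\Sigma_2,g)=c\,R_P(\Sigma,g)$ with $c>0$ independent of $P$. This remains true if bounded functions of the field on the cut are inserted on both sides.
\item[(c)] Reparametrising a boundary circle by $f\in\mathrm{Diff}(S^1)$ changes $R_P$ by a unitary $\Gamma_f$ on $\calH$ and a positive factor, both independent of $P$.
\item[(d)] $Z_P(\Sigma_1,g)\circ Z_P(\Sigma_2,g)=Z_P(\Sigma,g)$.
\end{enumerate}
Moreover, $F$ extends to a nowhere vanishing holomorphic function on $\calG(\Sigma)$.
\end{proposition}

\subsection{The results}

\begin{theorem}\label{main}
For every surface $\Sigma$ the amplitude has a unique holomorphic extension
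$$
Z_P(\Sigma,\cdot):\calG(\Sigma)\to\calH^{\otimes\ell}.
$$
It has the following properties for all allowable $g$.
\begin{enumerate}
\item[(KS1)] {\bf Covariance.} It is invariant under diffeomorphisms that respect the boundary parametrisations.
\item[(KS2)] {\bf Gluing.} Disjoint unions are mapped to tensor products, and $Z_P(\Sigma_1,g)\circ Z_P(\Sigma_2,g)=Z_P(\Sigma,g)$ for every cut.
\item[(KS3)] {\bf Reflection.} $Z_P(\Sigma,\overline g)=\overline{Z_P(\Sigma,g)}$.
\item[(KS4)] {\bf Nuclearity.} For any division of $\partial\Sigma$ into incoming and outgoing circles, $Z_P(\Sigma,g)$ is the kernel of a trace class operator.
\end{enumerate}
\end{theorem}

No condition is imposed on $g$ near the boundary. By (KS3) the adjoint operator belongs to the reversed cobordism with the conjugate metric, which is the unitarity axiom of \cite{KS}.

A Lorentzian metric $\sg$ on $\calC$ is called \emph{globally hyperbolic} if there is a function with timelike gradient that equals $0$ and $1$ on the two boundary circles. Allowable metrics $g_\epsilon$ \emph{approach $\sg$ non-tangentially} if, as $\epsilon\to0^+$,
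$$
g_\epsilon=-\sg+O(\epsilon),\quad \nu_\epsilon=\rmi\,\mathrm{vol}_\sg+O(\epsilon)\quad\text{in }C^\infty,\qquad
\Re\sigma_\epsilon\geq\delta\epsilon,\quad\Re\nu_\epsilon\geq\delta\epsilon .
$$
This condition does not depend on coordinates. Such families always exist, see Section \ref{lor}.

\begin{theorem}\label{lorentz}
Let $\sg$ be a smooth globally hyperbolic metric on $\calC$. There is a unitary $\mathsf U_P(\sg)$ on $\calH$, unique up to a phase, with the following property. For every non-tangential approach $g_\epsilon$ there are scalars $c_\epsilon$, independent of $P$, such that
$$
c_\epsilon Z_P(\calC,g_\epsilon)\to\mathsf U_P(\sg)\quad\text{strongly.}
$$
Up to phases, $\mathsf U_P$ is invariant under diffeomorphisms fixing the boundary, and multiplicative when $\calC$ is cut into two globally hyperbolic cylinders.
\end{theorem}

If $\der t$ and $\partial_t$ are both timelike, $\mathsf U_P(\sg)$ turns out to be the propagator of the Schr\"odinger equation \eqref{schr}, and we use this to fix its phase. Call a symmetric tensor \emph{strictly dominant} if at every point of $\calC$ it is a combination with positive coefficients of $e_1^2,e_2^2,e_1e_2$, where $e_1,e_2$ are independent future directed null covectors. This is the interior of the cone used in \cite[Definition 7]{S1}.

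\begin{theorem}\label{spec}
Let $\sg_\lambda$, $\lambda\in I\subset\R^N$, be Lorentzian metrics on $\calC$ for which $\der t$ and $\partial_t$ are timelike. Assume that $\lambda\mapsto\sg_\lambda$ extends holomorphically to a complex neighbourhood of the open set $I$. Let $\mathcal X\in\R^N$ be such that $\partial_{\mathcal X}\sg_{\lambda_0}$ is strictly dominant. Then for all $\psi_1,\psi_2\in\calH$ the analytic wavefront set of
$$
\lambda\mapsto\langle\psi_1,\mathsf U_P(\sg_\lambda)\psi_2\rangle
$$
over $\lambda_0$ is contained in $\{\tau\mid\tau(\mathcal X)\leq0\}$.
\end{theorem}

The metrics in this theorem are only smooth in $t$ and $x$.

\subsection{Discussion of the scope}
Theorem \ref{main} is the Hilbert space form of the axioms of \cite{KS}. Kontsevich and Segal also attach nuclear spaces to the boundary circles by taking limits over collars, and we do not discuss these. Of the axioms of \cite{S1} we verify the two that concern the scattering matrix alone, up to phases. We make no claim about the local algebras or about a dense set of smooth vectors. Theorem \ref{spec} concerns strictly dominant variations only.

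\section{The stress energy tensor on a cylinder}\label{cyl}

\subsection{Energy bounds}
Let $\phi(x),\pi(x)$ be the canonical fields on $\calH$ and let $\wick{\ \cdot\ }$ denote normal ordering with respect to $\Omega$. Let $\calP$ be the space of polynomials in the variables $\phi(f)$, $f\in C^\infty(S^1)$.

We use the following classical facts \cite{SH,Si}. Let $Q(x,\phi)$ be a real polynomial in $\phi$ of even degree, with bounded coefficients and with leading coefficient at least $\delta$. Then $W=\int\wick{Q(x,\phi(x))}\,\der x$ lies in $L^p(\mu)$ for all $p<\infty$, and its negative part satisfies
\begin{equation}\label{nelson}
W_-\leq\eta H_0+C_\eta\qquad\text{for every }\eta>0 .
\end{equation}
The constants depend only on $m$, $\delta$, the degree and the bound for the coefficients. Furthermore, $\calP$ is dense in $\operatorname{dom}H_0^{1/2}\cap\operatorname{dom}|W|^{1/2}$ for the natural norm.

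Put $W^0=\int\wick{\phi^{2q}}\,\der x$, or $W^0=0$ if $P=0$. Let $\calQ$ be the form domain with norm $\|\psi\|_\calQ^2=\langle\psi,(H_0+|W^0|+1)\psi\rangle$. We write $\calQ_0=\operatorname{dom}H_0^{1/2}$. The two null components of the stress energy tensor are
$$
T_\pm(f)=\tfrac14\int f\,\wick{J_\pm^2}\,\der x,\qquad J_\pm=\pi\pm\phi' .
$$

\begin{lemma}\label{energy}
For smooth $a,b,w$ and a polynomial $Q$ of degree at most $2q$ with smooth coefficients, the form
$$
T_-(a)+T_+(b)+\tfrac{m^2}2\int w\,\wick{\phi^2}\,\der x+\int\wick{Q}\,\der x
$$
is bounded on $\calQ$ and depends continuously on the coefficients. Suppose that the data are real, range over a bounded subset of $C^\infty$, and that $a,b,w$ and the coefficient of $\phi^{2q}$ in $Q$ are at least $\delta$. Then the form is bounded below by $\delta'\|\cdot\|_\calQ^2-C\|\cdot\|^2$, with uniform constants $\delta'>0$ and $C$. For $P=0$ the same holds with $Q$ omitted.
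\end{lemma}

\begin{proof}
Write $\omega_k=(m^2+k^2)^{1/2}$. The vector $J_\pm(f)\Omega$ has Fourier coefficients $\rmi(2\omega_k)^{-1/2}(\omega_k\mp k)\hat f_k$. Hence
\begin{equation}\label{quad}
T_\pm(f)=\der\Gamma(A)+a^*(K)+a(K^\sharp),
\end{equation}
where $\omega^{-1/2}A\,\omega^{-1/2}$ is bounded, and the pair creation and annihilation kernels $K,K^\sharp$ are bounded in modulus by
$$
C\left(|\hat f_{k+l}|+|\hat f_{-k-l}|\right)(\omega_k\mp k)(\omega_l\mp l)(\omega_k\omega_l)^{-1/2}.
$$
Since $\omega_k-|k|=O(|k|^{-1})$, these kernels are square summable. The form $\int w\,\wick{\phi^2}$ also has the structure \eqref{quad}. So all quadratic terms are bounded on $\calQ_0$. For real $Q$, applying \eqref{nelson} to $cW^0\pm\int\wick Q$ with large $c$ shows that the last term is bounded on $\calQ$. Complex $Q$ are treated by linearity.

Next we show that $T_\pm(v^2)\geq-C$ for real smooth $v$, by Fewster's argument \cite{Fe}. In expectation values on $\calP$,
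$$
T_\pm(v^2)=\frac1{8\pi}\sum_{j\in\mathbb Z}\wick{X_j^*X_j},\qquad X_j=J_\pm(ve^{\rmi jx}).
$$
The terms with indices $j$ and $-j$ are equal, and $\wick{X_j^*X_j}\geq-\|X_j\Omega\|^2$. For $\pm j\to+\infty$ we have $\|X_j\Omega\|^2=O(|j|^{-3})$. Summing gives the bound, uniformly for $v$ in bounded sets.

Finally $T_+(1)+T_-(1)+\frac{m^2}2\int\wick{\phi^2}=H_0$. So the form equals
$$
\tfrac\delta2(H_0+W^0)+T_-(a-\tfrac\delta2)+T_+(b-\tfrac\delta2)
+\tfrac{m^2}2\int(w-\tfrac\delta2)\wick{\phi^2}+\left(\int\wick Q-\tfrac\delta2W^0\right).
$$
The terms $T_\pm$ are bounded below. By \eqref{nelson} the last two terms, and also $W^0-|W^0|$, are bounded below by $-\eta H_0-C_\eta$ for any $\eta>0$.
\end{proof}

\subsection{The propagator of a complex metric}
The kernel of $(2\omega)^{-1}$ is $-\frac1{2\pi}\log|x-y|+c_m+o(1)$ near the diagonal. For a Riemannian metric \eqref{coords} we have $\operatorname{dist}_g\sim\rho^{1/2}|x-y|$ along the circles of constant $t$. Therefore $\wick{P(\phi)}_g=\wick{P_\rho(\phi)}$ on these circles, where
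$$
P_\rho=\exp\left(\tfrac12\left(c_m+\tfrac1{4\pi}\log\rho\right)\partial_\phi^2\right)P .
$$
This polynomial has the same leading coefficient as $P$, and it makes sense for all $g\in\calG(\calC)$. We define
\begin{align*}
H^0_g(t)&=T_-(\alpha)+T_+(\beta)+\tfrac{m^2}2\int\nu\,\wick{\phi^2}\,\der x,\\
H_g(t)&=H^0_g(t)+V(t),\qquad V(t)=\int\nu\,\wick{P_\rho(\phi)}\,\der x,
\end{align*}
with all coefficients evaluated at time $t$. The real part of $H_g(t)$ is obtained by taking real parts of the coefficients. By \eqref{three} and Lemma \ref{energy}, $H_g(t)$ is thus bounded and coercive on $\calQ$.

Lions' theorem \cite[Chapter 3]{LM} now states that $\psi\mapsto(\dot\psi+H_g\psi,\psi(0))$ is an isomorphism
$$
L^2([0,1];\calQ)\cap H^1([0,1];\calQ^*)\to L^2([0,1];\calQ^*)\times\calH,
$$
and that the space on the left embeds in $C([0,1];\calH)$. We denote by $U_P(t,t_0)$ the propagator of $\dot\psi+H_g\psi=0$, and put $U_P(g)=U_P(1,0)$. The isomorphism depends holomorphically on $g$, and so does its inverse. Hence
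\begin{equation}\label{hol}
U_P:\calG(\calC)\to\mathcal B(\calH)\quad\text{is holomorphic.}
\end{equation}

\subsection{The Feynman--Kac formula}
Put $d(g)=\langle\Omega,U_0(g)\Omega\rangle$. We regard $R_P(\calC,g)$ as an operator from the circle $t=0$ to the circle $t=1$.

\begin{proposition}\label{FK}
If $g$ is Riemannian, then $U_P(g)=d(g)\,R_P(\calC,g)$.
\end{proposition}

\begin{proof}
\underline{The free field:} Let $u$ be a smooth solution of $(\Delta_g+m^2)u=0$ on $\calC$ and $p=n^{-1}(\dot u-\rmi su')$. Then
$$
\dot u=np+\rmi su',\qquad \dot p=(\rmi sp)'-(nu')'+m^2\nu u .
$$
Since $H^0_g=\int\wick{\frac n2(\pi^2+\phi'^2)-s\pi\phi'+\frac{m^2}2\nu\phi^2}\,\der x$, these equations say that
$$
\Phi_t=\int(p\,\phi+\rmi u\,\pi)\,\der x\qquad\text{satisfies}\qquad\dot\Phi_t+[H_g^0(t),\Phi_t]=0
$$
as a form on $\calP$.

Let $\psi(t)=U_0(t,0)\psi_0$ with $\psi_0\in\calP$. Let $\numb$ be the number operator and $w_L=\min(\numb+1,L)$. The pair terms in \eqref{quad} are bounded relative to $\numb+1$ and change $\numb$ by two. So $w_LH^0_gw_L^{-1}-H^0_g$ is a bounded operator, uniformly in $L$ and $t$. The energy estimate for $w_L\psi$ then gives $(\numb+1)\psi\in L^2([0,1];\calQ_0)$, and hence $\Phi_t\psi(t)\in L^2([0,1];\calQ_0)$. Testing against $\calP$ shows that $\Phi_t\psi(t)$ solves the same equation as $\psi$. By uniqueness,
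\begin{equation}\label{ward}
\Phi_1U_0(g)=U_0(g)\Phi_0\qquad\text{on }\calP .
\end{equation}

View $U_0(g)$ as a linear functional $X$ on $\calP\otimes\calP$. Let $v$ be the boundary value of $u$, so that $\Lambda v=(-p|_{t=0},p|_{t=1})$. Let $\partial_v$ be the directional derivative, which is an annihilation operator, and let $\partial_v^\dagger$ be its transpose. Then \eqref{ward} reads
$$
\left(\partial_v+\langle(\Lambda-\omega)v,\varphi\rangle\right)X=0 ,
$$
or equivalently $\partial_{v+y}X=-\partial_y^\dagger X$ with $y=(2\omega)^{-1}(\Lambda-\omega)v$. The map $v\mapsto v+y=(2\omega)^{-1}(\Lambda+\omega)v$ is bijective on smooth functions. So these equations determine $X$ recursively from its value on $\Omega\otimes\Omega$. By Proposition \ref{riem}(a) they are also satisfied by $R_0$. Hence $U_0(g)=d(g)R_0(\calC,g)$. The same applies to every subinterval of $[0,1]$.

\underline{Bounded potentials:} Let $W(t,\varphi)$ be bounded and measurable, and let $U^W$ be the propagator of $H^0_g+W$ from $0$ to $1$. Write $\phi_t$ for the restriction of the field to time $t$. The Dyson series and Proposition \ref{riem}(b) give, for bounded $\chi_0,\chi_1\geq0$,
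\begin{equation}\label{FKb}
\langle\chi_1,U^W\chi_0\rangle=d(g)\,\mathbb E_\calC\left[\chi_1(\phi_1)\chi_0(\phi_0)\,e^{-\int_0^1W(t,\phi_t)\der t}\right].
\end{equation}
Indeed, in each term of the series the scalar factor does not depend on the inserted functions, and it equals $d(g)$ when they are all $1$. Here $d(g)\neq0$, because $U_0(g)$ is a product of non-zero short time propagators, each a multiple of a positive kernel.

\underline{Removal of the cutoff:} Put $V_k=\max(-k,\min(V,k))$ and let $\psi_k$ be the solution with potential $V_k$ and initial value $\chi_0$. By Lemma \ref{energy} and \eqref{nelson},
$$
\sup_t\|\psi_k\|^2+\int_0^1\langle\psi_k,(H_0+\min(V_+,k))\psi_k\rangle\,\der t\leq C .
$$
By lower semicontinuity any weak limit $\psi$ satisfies this bound with $V_+$ in place of $\min(V_+,k)$. The form norms of $H_0+|V(t)|+1$ and $\calQ$ are uniformly equivalent on their common core $\calP$, so $\psi\in L^2([0,1];\calQ)$. For $\chi\in\calP$ we have $V_k\chi\to V\chi$ in $L^2([0,1];\calH)$. Hence $\psi$ solves $\dot\psi+H_g\psi=0$, and $\psi_k(1)\to U_P(g)\chi_0$ weakly.

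On the right hand side of \eqref{FKb}, first take $W=-\min(V_-,k)$. The left hand side is bounded uniformly in $k$ by \eqref{nelson}. So $\exp\int_0^1V_-(t,\phi_t)\,\der t$ is integrable, by monotone convergence. For $W=V_k$ we can therefore pass to the limit by dominated convergence. Finally $\int_0^1V(t,\phi_t)\,\der t=V_g$, as one sees by computing $V_g$ with a mollifier in the variable $x$ alone.
\end{proof}

\subsection{The free amplitudes do not vanish}
We call $\Psi\in\calH^{\otimes\ell}$ \emph{Gaussian} if $\Psi=c\,e^{\frac12a^*(K)}\Omega$ with $c\neq0$ and $K$ a symmetric Hilbert--Schmidt operator. Finiteness of the norm forces $\|K\|<1$. The vectors $R_0(\Sigma,g)$ are Gaussian, and so are their contractions with one another and with $\Omega$. We need two facts.
\begin{itemize}
\item[(G1)] The bilinear pairing $(\Psi_1,\Psi_2)=\int\Psi_1\Psi_2\,\der\mu$ of two Gaussian vectors is not zero. Indeed, it equals $c_1c_2\det(1-K_1K_2)^{-1/2}$.
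\item[(G2)] If $\Psi(g)$ is holomorphic on $\calG(\calC)$ and Gaussian for Riemannian $g$, then it is Gaussian whenever $\langle\Omega,\Psi(g)\rangle\neq0$. Indeed, a vector with non-zero vacuum component is Gaussian if and only if its $k$-particle components satisfy certain polynomial identities, and the identity principle applies to these.
\end{itemize}

\begin{lemma}\label{gauss}
Let $g\in\calG(\calC)$. Let $\Psi$ be $\Omega$ or the vector $R_0$ of a Riemannian disc. Then $d(g)\neq0$, and the transpose $U_0(g)^{\mathtt t}$ maps $\Psi$ to a Gaussian vector.
\end{lemma}

\begin{proof}
Put $d(t,t_0)=\langle\Omega,U_0(t,t_0)\Omega\rangle$. Since $H_g^0(t)^*\Omega$ is bounded in $\calH$, we have $|d(t,t_0)-1|\leq C(t-t_0)$. By Proposition \ref{FK} and (G2), both $U_0(t,t_0)\Omega$ and $U_0(t,t_0)^{\mathtt t}\Omega$ are Gaussian if $d(t,t_0)\neq0$. Now
$$
d(t,0)=\left(U_0(t,t_0)^{\mathtt t}\Omega,\,U_0(t_0,0)\Omega\right).
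$$
So (G1) and induction over a fine partition of $[0,1]$ give $d(g)\neq0$. The vacuum component of $U_0(g)^{\mathtt t}\Psi$ is $(U_0(g)\Omega,\Psi)$, which is non-zero by (G1). The claim follows from (G2).
\end{proof}

\section{Continuation on an arbitrary surface}\label{surf}

\subsection{Metrics that are real near a graph}
Remove an open collar of $\partial\Sigma$ and triangulate the rest. Let $\gamma$ be the union of the one-skeleton and of one interior point of each triangle. A thin closed regular neighbourhood $Y$ of $\gamma$ has the form $Y^{(1)}\sqcup Y^{(0)}$, where $Y^{(1)}$ is a thickened graph and $Y^{(0)}$ is a union of discs. The closure of $\Sigma\setminus Y$ is a disjoint union of cylinders $\calC_i$. Each of them starts on $\partial Y^{(1)}$ and ends on a disc or on $\partial\Sigma$. We fix identifications $\calC_i\cong\calC$ compatible with the parametrisation of $\partial\Sigma$.

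Let $\calG_Y$ be the set of allowable metrics that are Riemannian on $Y$. For $g\in\calG_Y$ put
$$
E_P(g)=R_P(Y^{(0)},g)\circ\Big(\bigotimes_iU_P(g|_{\calC_i})\Big)R_P(Y^{(1)},g)\in\calH^{\otimes\ell},
\qquad R_P^Y(g)=\frac{E_P(g)}{\langle\Omega,E_0(g)\rangle}.
$$

\begin{lemma}\label{partial}
The map $R^Y_P$ is well defined and locally bounded on $\calG_Y$. It is holomorphic along holomorphic families of metrics whose restriction to $Y$ is constant. For Riemannian $g$ it equals $R_P(\Sigma,g)$.
\end{lemma}

\begin{proof}
The denominator is the pairing of $R_0(Y^{(1)},g)$ with a tensor product of vectors $U_0^{\mathtt t}\Psi$ as in Lemma \ref{gauss}. By (G1) it does not vanish. It is continuous, and the numerator is locally bounded, by Proposition \ref{riem}(a) and \eqref{hol}. Holomorphy follows from \eqref{hol}. For Riemannian $g$, Propositions \ref{riem}(b) and \ref{FK} give $E_P(g)=c\,R_P(\Sigma,g)$ with $c$ independent of $P$. Taking $P=0$ identifies $c$ with the denominator.
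\end{proof}

Given $J\geq3$, move $\gamma$ by $J$ small isotopies in general position, so that no point lies on three of the resulting sets. Choose thin regular neighbourhoods $Y_1,\dots,Y_J$. There are then smooth functions $0\leq\chi_j\leq1$ such that $\chi_j=0$ near $Y_j$, and at each point $\chi_j=1$ for all but at most two $j$. The functions $\eta_j=\chi_j/\sum_l\chi_l$ satisfy
\begin{equation}\label{eta}
\sum_{j=1}^J\eta_j=1,\qquad 0\leq\eta_j\leq\frac1{J-2},\qquad \eta_j=0\text{ near }Y_j .
\end{equation}

\subsection{Combining the partial continuations}
We use the following case of the cross theorem of Siciak and Zahariuta \cite[Chapter 5]{JP}. Let $D\subset\C^N$ be a bounded convex domain with $A=D\cap\R^N\neq\emptyset$. Let $\mathfrak h$ be the relative extremal function of $A$ in $D$. It is plurisubharmonic, takes values in $[0,1]$ and vanishes on $A$. Suppose that $f$ is defined on the cross
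$$
X=\bigcup_{j=1}^JA^{j-1}\times D\times A^{J-j}
$$
and is holomorphic in the $j$-th variable when the other variables lie in $A$. Then $f$ has a unique holomorphic extension to $\{\sum_j\mathfrak h(\zeta_j)<1\}$, and the extension is bounded by $\sup_X|f|$. For bounded functions this carries over to values in a Hilbert space by taking inner products.

Fix $g\in\calG(\Sigma)$ and write it in the form \eqref{polar}. For a complex function $w$ and a complex $g_0$-symmetric endomorphism field $h$ put
$$
G(w,h)=g_0\left(e^{wB/2}(1+h)e^{wB/2}\,\cdot,\cdot\right).
$$
Then $G(\rmi,0)=g$. The real part of $w$ acts by a real change of frame. So by compactness there is $\delta\in(0,1)$ such that $G(w,h)$ is allowable whenever $|\Im w|\leq1+\delta$ and $\|h\|_{C^0}\leq\delta$. Under these conditions it is Riemannian wherever $w$ and $h$ are real.

\begin{proposition}\label{tube}
There are $k\in\mathbb N$, $r>0$ and a bounded holomorphic map $f_g$ on
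$$
\mathcal U=\left\{(w,h)\mid w\in\C,\ \operatorname{dist}(w,[0,\rmi])<r,\ \|h\|_{C^k}<r\right\}
$$
such that $f_g(w,h)=R_P(\Sigma,G(w,h))$ for real $(w,h)\in\mathcal U$.
\end{proposition}

\begin{proof}
Choose $J$ so large that, with $L=(J-2)(1+\delta)$,
$$
L_1:=\frac{L}{1+\delta/2}>J .
$$
Consider the rectangle $\{|\Re\zeta|<M,\ 0<\Im\zeta<L_1\}$. The harmonic measure at $\zeta=\rmi$ of its three non-real sides tends to $1/L_1$ as $M\to\infty$. Fix $M\geq2$ for which it is less than $1/J$.

For pairs $\zeta_j=(z_j,h_j)$ with $z_j\in\C$, $|\Re z_j|\leq3M$, $|\Im z_j|\leq L$ and $\|h_j\|_{C^0}\leq\delta$ put
$$
\widetilde G(\zeta_1,\dots,\zeta_J)=G\Big(\sum_j\eta_jz_j,\ \sum_j\eta_jh_j\Big).
$$
Suppose that all pairs except $\zeta_j$ are real. By \eqref{eta} the metric $\widetilde G$ is then allowable, and its restriction to $Y_j$ is Riemannian and independent of $\zeta_j$. On this set we define $f=R_P^{Y_j}\circ\widetilde G$. By Lemma \ref{partial} these definitions agree when all pairs are real, and $f$ is separately holomorphic. The parameters with $h_1=\dots=h_J=0$ form a compact set. So local boundedness gives $k$, $r_1\in(0,\delta]$ and $C$ such that $\|f\|\leq C$ if all $\|h_j\|_{C^k}<r_1$.

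Let $E$ be a finite dimensional space of real fields $h$. We apply the cross theorem with
$$
D=\{|\Re z|<3M,\ |\Im z|<L\}\times\{h\in E\otimes\C\mid\|h\|_{C^k}<r_1\}.
$$
Choose $r<\min\left(\delta/2,\ r_1/(1+M+L_1)\right)$, and let $(w,h)\in\mathcal U$ with $h\in E\otimes\C$. The map
$$
\zeta\mapsto(\Re w+\zeta\Im w,\ \Re h+\zeta\Im h)
$$
sends the rectangle into $D$, its real side into $A$, and $\rmi$ to $(w,h)$. Since $\mathfrak h$ is subharmonic along this map, $\mathfrak h(w,h)<1/J$. Hence the diagonal point $\zeta_1=\dots=\zeta_J=(w,h)$ lies in the domain of the extension of $f$. At this point $\widetilde G=G(w,h)$.

Restriction to the diagonal thus gives a holomorphic map, bounded by $C$, on the convex set $\mathcal U\cap(\C\times(E\otimes\C))$, with the required values at real points. These maps are compatible for different $E$, because real points form a set of uniqueness. The constants $k,r,C$ do not depend on $E$, so together the maps define $f_g$.
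\end{proof}

\subsection{Proof of Theorem \ref{main}}
For $w\in[0,\rmi]$ the map $h\mapsto G(w,h)$ is an affine chart around $G(w,0)$. So $f_g(w,\cdot)$ defines a holomorphic function near $G(w,0)$. For small $\tau\in\C$ and small $h$ we have
$$
G(w+\tau,h)=G(w,h^\tau),\qquad 1+h^\tau=e^{\tau B/2}(1+h)e^{\tau B/2}.
$$
The identity $f_g(w+\tau,h)=f_g(w,h^\tau)$ holds for real arguments, and hence for all $w$ near $[0,\rmi]$ and all small $\tau,h$. The local functions therefore form an analytic continuation along the path $g_0e^{\rmi yB}$, $0\leq y\leq1$. Its initial germ is the unique germ at $g_0$ that agrees with $R_P$ on Riemannian metrics. We define $R_P(\Sigma,g)=f_g(\rmi,0)$.

Let $\tilde g$ be close to $g$. The decomposition \eqref{polar} is continuous, so the path of $\tilde g$ has the form $G(\rmi y,h_y)$, with $h_y$ small and continuous in $y$, and $h_0$ real. The germs of $f_g(\rmi y,\cdot)$ at $h_y$ form an analytic continuation along this path, with the correct initial germ. Continuation along a given path is unique, so $R_P(\Sigma,\tilde g)=f_g(\rmi,h_1)$. This is holomorphic in $\tilde g$. Hence $R_P$ and $Z_P=FR_P$ are holomorphic on $\calG(\Sigma)$.

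Uniqueness and (KS1)--(KS3) follow from the identity principle and Proposition \ref{riem}(d). For (KS3) note that $g\mapsto\overline{Z_P(\Sigma,\overline g)}$ is holomorphic. For (KS4) cut off a collar of the incoming boundary. By (KS2) the operator is then a product of two Hilbert--Schmidt operators. \qed

The identity principle also extends Proposition \ref{FK}. For all $g\in\calG(\calC)$,
\begin{equation}\label{ZU}
Z_P(\calC,g)=\frac{F(\calC,g)}{d(g)}\,U_P(g).
\end{equation}
Likewise, if $R_P^f$ is the normalised amplitude after a reparametrisation, then Proposition \ref{riem}(c) says that $\langle\Omega,\Gamma_fR_0\rangle R_P^f=\Gamma_fR_P$. This identity holds for all allowable $g$. The scalar in it does not vanish, since $R_0\neq0$.

\section{Lorentzian boundary values}\label{lor}

\subsection{Proof of Theorem \ref{lorentz}}
Suppose first that $\der t$ and $\partial_t$ are timelike. Then
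$$
-\sg=\rho\,(\der x-a\,\der t)(\der x+b\,\der t),\qquad \rho,a,b>0 .
$$
This is \eqref{coords} with $\alpha=\rmi a$, $\beta=\rmi b$ and $\nu=\rmi w$, where $w=\rho(a+b)/2$ is the volume density. By \eqref{roots}, adding $\epsilon$ to $\alpha$, $\beta$ and $\nu$ gives a non-tangential approach. We have $H_{-\sg}=\rmi\mathsf H$ with
$$
\mathsf H(t)=T_-(a)+T_+(b)+\int w\,\wick{\tfrac{m^2}2\phi^2+P_\rho(\phi)}\,\der x .
$$
By Lemma \ref{energy} these are closed, symmetric, semibounded forms with the constant domain $\calQ$, and they are smooth in $t$. By Kisy\'nski's theorem \cite{Ki} the equation
\begin{equation}\label{schr}
\rmi\dot\psi=\mathsf H(t)\psi
\end{equation}
has a unitary propagator, and solutions with initial value in $\calQ$ lie in $C([0,1];\calQ)\cap C^1([0,1];\calQ^*)$. Let $\mathsf U_P(\sg)$ be the propagator from $0$ to $1$.

Let $g_\epsilon$ be any non-tangential approach. Since $n=\nu/\rho$ and $s=-\rmi g_{tx}/\rho$, the coefficients of $H_{g_\epsilon}$ differ from those of $\rmi\mathsf H$ by $O(\epsilon)$. In particular their real parts are $O(\epsilon)$ in $C^\infty$. Evaluating \eqref{roots} at $\tau=-\Im\alpha_\epsilon$ and at $\tau=\Im\beta_\epsilon$ shows that $\Re\alpha_\epsilon,\Re\beta_\epsilon\geq\delta\epsilon$. So Lemma \ref{energy} applies to $\epsilon^{-1}\Re H_{g_\epsilon}$ with uniform constants, and
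\begin{equation}\label{visc}
\Re\langle\psi,H_{g_\epsilon}\psi\rangle\geq\delta\epsilon\|\psi\|_\calQ^2-C\epsilon\|\psi\|^2,\qquad
\|H_{g_\epsilon}-\rmi\mathsf H\|_{\calQ\to\calQ^*}\leq C\epsilon .
\end{equation}
The first inequality gives $\|U_P(g_\epsilon)\|\leq e^{C\epsilon}$.

Let $\psi$ solve \eqref{schr} with $\psi(0)\in\calQ$, and let $\psi_\epsilon$ solve the equation for $g_\epsilon$ with the same initial value. The difference $\xi=\psi_\epsilon-\psi$ satisfies $\dot\xi+H_{g_\epsilon}\xi=-(H_{g_\epsilon}-\rmi\mathsf H)\psi$. By \eqref{visc},
$$
\tfrac12\tfrac{\der}{\der t}\|\xi\|^2\leq-\delta\epsilon\|\xi\|_\calQ^2+C\epsilon\|\xi\|^2+C\epsilon\|\xi\|_\calQ\|\psi\|_\calQ
\leq C\epsilon\left(\|\xi\|^2+\|\psi\|_\calQ^2\right).
$$
Hence $\|\xi(1)\|=O(\epsilon^{1/2})$. By density $U_P(g_\epsilon)\to\mathsf U_P(\sg)$ strongly. In view of \eqref{ZU} we can take $c_\epsilon=d(g_\epsilon)/F(\calC,g_\epsilon)$.

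For a general globally hyperbolic $\sg$, use the given temporal function as $t$ and keep $x$ constant along its gradient lines. In these coordinates $\der t$ and $\partial_t$ are timelike. They change the parametrisation of the outgoing circle by a diffeomorphism. By (KS1) and the remark after \eqref{ZU}, this changes $Z_P$ only by a fixed unitary and a non-zero scalar independent of $P$. So the limit exists and is unitary.

If two scalar multiples of one family of operators converge strongly to unitaries, then the limits agree up to a phase. This proves uniqueness. Pull-backs and restrictions of non-tangential approaches are non-tangential. So invariance and multiplicativity follow from (KS1) and (KS2) by passing to the limit. \qed

\subsection{The scattering matrix}
Consider a globally hyperbolic metric on $\R\times S^1$ with Cauchy circles, and its globally hyperbolic perturbations of compact support. The region between two disjoint spacelike Cauchy circles is a globally hyperbolic cylinder. Indeed, by \cite{BS} the two circles are the zero sets of temporal functions $t_1$ and $t_2$, and $t_1/(t_1-t_2)$ has timelike gradient between them. For such a region containing the perturbations in its interior we put, in the convention of \cite{S1},
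$$
S(\sg',\sg)=\mathsf U_P(\sg')^{-1}\,\mathsf U_P(\sg).
$$
Moving the outgoing circle changes $S$ by a phase. Moving the incoming circle conjugates it by a unitary that does not depend on the perturbation.

\begin{corollary}\label{scatt}
Up to phases, $S(\sg',\sg)$ is unchanged if $\sg'$ is pulled back by a diffeomorphism supported in the interior of the region. Suppose that a Cauchy circle for $\sg+h_2$ has the support of $h_1$ strictly in its past and that of $h_3$ strictly in its future. Then, up to a phase,
$$
S(\sg,\sg+h_1+h_2+h_3)=S(\sg,\sg+h_2+h_3)\,S(\sg+h_2,\sg+h_1+h_2),
$$
provided that all these metrics are globally hyperbolic.
\end{corollary}

\begin{proof}
The first claim is the invariance in Theorem \ref{lorentz}. For the second, choose the region so large that it contains the separating circle, and cut along this circle. The earlier factor of $\mathsf U_P$ does not depend on $h_3$ and the later one does not depend on $h_1$. Hence, up to a phase,
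$$
\mathsf U_P(\sg+h_1+h_2+h_3)=\mathsf U_P(\sg+h_2+h_3)\,\mathsf U_P(\sg+h_2)^{-1}\,\mathsf U_P(\sg+h_1+h_2).\qedhere
$$
\end{proof}

These are the conditions (SE1) and (SE3)(3) of \cite{S1}.

\subsection{Proof of Theorem \ref{spec}}
Write $\sg=\rho\,e_1e_2$ with $e_1=a\,\der t-\der x$ and $e_2=b\,\der t+\der x$. Evaluating a variation of $\sg$ on the null vectors $\partial_t+a\partial_x$ and $\partial_t-b\partial_x$, and taking its trace, shows that it is strictly dominant exactly when the variations of $a$, $b$ and $w$ are positive. This is an open condition. So it holds for $\partial_{\mathcal Y}\sg_\lambda$, uniformly for $\lambda$ near $\lambda_0$ and $\mathcal Y$ near $\mathcal X$.

At the complex parameter $\lambda-\rmi\epsilon\mathcal Y$ we have $\alpha=\rmi a+\epsilon\,\partial_{\mathcal Y}a+O(\epsilon^2)$, and similarly for $\beta$ and $\nu$. For small $\epsilon$ the metric $-\sg_{\lambda-\rmi\epsilon\mathcal Y}$ is therefore allowable, and \eqref{visc} holds with uniform constants. Thus $\langle\psi_1,U_P(-\sg_z)\psi_2\rangle$ is bounded and holomorphic in $z$ on a wedge containing the direction $-\rmi\mathcal X$. By the proof of Theorem \ref{lorentz} its boundary value is $\langle\psi_1,\mathsf U_P(\sg_\lambda)\psi_2\rangle$. The analytic wavefront set of such a boundary value lies in the dual cone of the wedge \cite[Theorem 8.4.8]{Ho}, which gives the claim. \qed

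\appendix

\section{The Riemannian amplitudes and the determinant}\label{app}

We prove Proposition \ref{riem}, following the approach of \cite{Pi,Lin}.

\underline{Part (a):} The operator $\Lambda$ is a classical pseudodifferential operator of order one, and $\Lambda\geq\delta\omega$. For $m=0$ the energy is conformally invariant. So in that case $\Lambda$ is, modulo smoothing operators, the pull-back of the form of $|\partial_x|$ by a diffeomorphism $f$ of each circle. This pull-back differs from $|\partial_x|$ by a multiple of the smooth kernel
$$
\frac{f'(x)f'(y)}{\sin^2\frac12(f(x)-f(y))}-\frac1{\sin^2\frac12(x-y)} .
$$
The mass contributes terms of order $-1$. Hence $\Lambda-\omega$ has order $-1$, and $\omega^{-1}(\Lambda-\omega)$ is of trace class.

The boundary field $\varphi$ has covariance $(\Lambda+\omega)^{-1}$. Given $\varphi$, the field is the solution with boundary value $\varphi$ plus an independent Dirichlet field. Therefore
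\begin{equation}\label{R0}
R_0=\det\!\left((2\omega)^{-1}(\Lambda+\omega)\right)^{\frac12}e^{-\frac12\langle\varphi,(\Lambda-\omega)\varphi\rangle},\qquad
R_P=R_0\,\mathbb E_\Sigma\left[e^{-V_g}\mid\varphi\right].
\end{equation}
The vector $R_0$ is continuous in $g$. Since $\Lambda\geq\delta\omega$, it lies in $L^p(\mu)$ for some $p>2$.

Embed $\Sigma$ isometrically in a closed surface. On a closed surface Nelson's estimate gives $e^{-V_g}\in L^p$ for all $p<\infty$ \cite{Pi,Lin,Si}. It depends only on bounds for the logarithmic singularity of the Green function, and so it is locally uniform in the metric. The field of the closed surface has the same conditional law on $\Sigma$ given $\varphi$. Its boundary covariance is $(\Lambda+\Lambda_{\mathrm{ext}})^{-1}$, where $\Lambda_{\mathrm{ext}}-\omega$ has order $-1$. So the law of our field has a density in some $L^p$, $p>1$, with respect to it, and Nelson's estimate holds for $\mathbb E_\Sigma$ too. Finally
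$$
\|R_P\|^2\leq\mathbb E_\Sigma\left[R_0(\varphi)\,e^{-2V_g}\right],
$$
which is locally bounded by H\"older's inequality.

\underline{Parts (b) and (c):} In the measure $R_0(\Sigma_1)R_0(\Sigma_2)\,\der\mu$ the terms $\omega$ on the cut cancel. This measure is therefore a multiple of the joint law of the field of $\Sigma$ on the cut and on $\partial\Sigma$. Given these data, the fields on $\Sigma_1$ and $\Sigma_2$ are independent, and $V_g$ is the sum of the two interactions. This proves (b).

By the kernel computation above, $\mu$ is quasi-invariant under $\varphi\mapsto\varphi\circ f$. Let $\Gamma_f$ be the induced unitary action on half-densities. In \eqref{R0} the conditional expectation and the form of $\Lambda$ do not depend on the parametrisation. The change of the factor $e^{\frac12\langle\varphi,\omega\varphi\rangle}$ is, up to a constant, the square root of the Radon--Nikodym derivative. This proves (c).

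\underline{Part (d):} By (b) it suffices to take $P=0$. Let $\Lambda_\gamma$ be the sum of the two Dirichlet-to-Neumann operators on the cut, with Dirichlet conditions on $\partial\Sigma$. Integrating the two exponentials in \eqref{R0} over the cut gives the exponential for $\Sigma$, multiplied by $\det((2\omega)^{-1}\Lambda_\gamma)^{-1/2}$. The gluing formula of Burghelea, Friedlander and Kappeler \cite{BFK} states that
$$
{\det}_\zeta(\Delta_\Sigma+m^2)={\det}_\zeta(\Delta_{\Sigma_1}+m^2)\,{\det}_\zeta(\Delta_{\Sigma_2}+m^2)\,{\det}_\zeta(\rho^{-\frac12}\Lambda_\gamma)
$$
up to a local factor. In two dimensions the logarithm of this factor is a universal multiple of the integrated geodesic curvature of the cut. It vanishes because the formula is symmetric in the two sides. Since $(2\omega)^{-1}\Lambda_\gamma-1$ has order $-2$,
$$
{\det}_\zeta(\rho^{-\frac12}\Lambda_\gamma)={\det}_\zeta(2\rho^{-\frac12}\omega)\,\det\!\left((2\omega)^{-1}\Lambda_\gamma\right).
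$$
Together with \eqref{F} this gives (d).

\underline{Continuation of $F$:} Let $g$ be allowable and $y\geq0$. The forms
$$
\int_\Sigma\left(\sigma(\der\overline u,\der u)+(m^2+y)\nu|u|^2\right)\qquad\text{and}\qquad\langle v,(\omega+y\rho^{\frac12})v\rangle
$$
are coercive. So $\Delta_g+m^2$ and $\rho^{-1/2}\omega$ are holomorphic families of invertible elliptic operators with the negative real axis as a common ray of minimal growth. Their zeta determinants are holomorphic and non-zero \cite{Se}.

The operator $\Lambda$ is a holomorphic family of classical pseudodifferential operators with $\Re\Lambda\geq\delta\omega$. The symbols of order one and zero of $\Lambda-\omega$ vanish for Riemannian $g$, and hence for all $g$. So the Fredholm determinant in \eqref{F} is holomorphic and non-zero as well. The roots in \eqref{F} exist because $\calG(\Sigma)$ is contractible. \qed

\begin{thebibliography}{99}
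\bibitem{BJM} J.~Barata, C.~J\"akel and J.~Mund, \emph{The $P(\varphi)_2$ model on de Sitter space}, Mem. Amer. Math. Soc. 281 (2023).
\bibitem{BGKR} G.~Baverez, C.~Guillarmou, A.~Kupiainen and R.~Rhodes, \emph{Semigroup of annuli in Liouville CFT}, preprint (2024).
\bibitem{BS} A.~Bernal and M.~S\'anchez, \emph{Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions}, Lett. Math. Phys. 77 (2006), 183--197.
\bibitem{BFK} D.~Burghelea, L.~Friedlander and T.~Kappeler, \emph{Meyer--Vietoris type formula for determinants of elliptic differential operators}, J. Funct. Anal. 107 (1992), 34--65.
\bibitem{Fe} C.~J.~Fewster, \emph{A general worldline quantum inequality}, Class. Quantum Grav. 17 (2000), 1897--1911.
\bibitem{GW} C.~G\'erard and M.~Wrochna, \emph{Analytic Hadamard states, Calder\'on projectors and Wick rotation near analytic Cauchy surfaces}, Comm. Math. Phys. 366 (2019), 29--65.
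\bibitem{GKRV} C.~Guillarmou, A.~Kupiainen, R.~Rhodes and V.~Vargas, \emph{Segal's axioms and bootstrap for Liouville theory}, arXiv:2112.14859.
\bibitem{HT} A.~Henriques and J.~Tener, \emph{Integrating positive energy representations of the Virasoro algebra to the semigroup of annuli}, preprint (2025).
\bibitem{Ho} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.
\bibitem{JP} M.~Jarnicki and P.~Pflug, \emph{Separately analytic functions}, European Mathematical Society, 2011.
\bibitem{Ki} J.~Kisy\'nski, \emph{Sur les op\'erateurs de Green des probl\`emes de Cauchy abstraits}, Studia Math. 23 (1964), 285--328.
\bibitem{KS} M.~Kontsevich and G.~Segal, \emph{Wick rotation and the positivity of energy in quantum field theory}, Q. J. Math. 72 (2021), 673--699.
\bibitem{Lin} J.~Lin, \emph{The Bayes principle and Segal axioms for $P(\phi)_2$, with application to periodic covers}, preprint (2024).
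\bibitem{LM} J.-L.~Lions and E.~Magenes, \emph{Non-homogeneous boundary value problems and applications I}, Springer, 1972.
\bibitem{OS} K.~Osterwalder and R.~Schrader, \emph{Axioms for Euclidean Green's functions II}, Comm. Math. Phys. 42 (1975), 281--305.
\bibitem{Pi} D.~Pickrell, \emph{$P(\phi)_2$ quantum field theories and Segal's axioms}, Comm. Math. Phys. 280 (2008), 403--425.
\bibitem{Se} R.~Seeley, \emph{Analytic extension of the trace associated with elliptic boundary problems}, Amer. J. Math. 91 (1969), 963--983.
\bibitem{Si} B.~Simon, \emph{The $P(\phi)_2$ Euclidean (quantum) field theory}, Princeton University Press, 1974.
\bibitem{SH} B.~Simon and R.~H{\o}egh-Krohn, \emph{Hypercontractive semigroups and two dimensional self-coupled Bose fields}, J. Funct. Anal. 9 (1972), 121--180.
\bibitem{S1} A.~Strohmaier, \emph{An analytic approach to the stress energy tensor in quantum field theory}, arXiv:2508.00487.
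\bibitem{S2} A.~Strohmaier, \emph{Microlocal properties of Cauchy evolution under metric variations}, arXiv:2611.12488.
\bibitem{W} E.~Witten, \emph{A note on complex spacetime metrics}, arXiv:2111.06514.
\end{thebibliography}

\end{document}
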